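\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\R}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\sw}{\mathfrak{sl}}
\newcommand{\e}{\mathbf e}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Quantum $\W$--algebras as monodromy of ordinary $\W$--algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

\subsection{}
The quantum $\W$--algebra $\W_{q,p}(\g)$ was introduced in \cite{SKAO} for $\sw_2$ and in \cite{FF,AKOS} for $\sw_N$. For simply-laced $\g$, Feigin and Frenkel \cite{FF} defined it as the commutant of screening charges in a deformed Heisenberg algebra. Frenkel and Reshetikhin \cite{FR} extended the definition to all simple $\g$, using a two-parameter deformation of the Cartan matrix. The deformed relations were postulated, and then justified by their limits. In particular, the ordinary $\W$--algebra $\W_\beta(\g)$ appears when $q\to1$ with $p=q^{1-\beta}$.

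The two algebras also look alike at a fixed value of $q$, see \cite{LP,FJMOP}. It was expected in \cite{FF} that the intertwining operators and the homological methods of the ordinary theory would carry over. A limit, however, gives no map between the algebras or between their modules.

\subsection{}
In this paper we construct $\W_{q,p}(\g)$ out of the ordinary $\W$--algebras, for every simple $\g$, with no deformed formula as input.

The Fock modules of momenta $u$ and $-u$ over the Virasoro algebra are isomorphic for generic $u$. Attach this isomorphism, the reflection operator, to each vertex of the {\em affine} Dynkin diagram. The result is an action of the affine Weyl group on functions of $\la\in\h$ with values in the Fock space. The translations give a system of difference equations with rational coefficients.

Theorem \ref{main1} says that {\em the connection matrices of this system are the reflection operators of $\W_{q,p}(\g)$, and its canonical solution transforms the ordinary screening charges into the deformed ones.} The deformed Virasoro current of \cite{SKAO} and the deformed Cartan matrix of \cite{FR} come out of the computation.

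\subsection{}
From this we obtain an isomorphism (Theorem \ref{main2})
\begin{equation}\label{iso}
\W_{q,p}(\g)\simeq\W_\beta(\wh\g).
\end{equation}
The right hand side is the commutant of the {\em undeformed} screening charges and reflection operators of the affine Toda theory \cite{FF2}. The parameter $q$ enters it in one place: the zeroth screening current is multiplied by a power of $z$ whose exponent is proportional to $1/\log q$. It is essential that we allow operators which are entire in the zero modes, and not only Fourier coefficients of local fields (compare \cite{Y}).

Near a given highest weight only a proper subdiagram $K$ of the affine diagram matters. We prove that there $\W_{q,p}(\g)$ and the ordinary $\W$--algebra of $K$ act on the Fock modules by the same operators (Theorem \ref{main3}). They therefore have the same submodules, intertwining operators and irreducible highest weight modules. In particular, the irreducible characters of $\W_{q,p}(\g)$ are given by Kazhdan--Lusztig polynomials in all types.

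Theorems \ref{main2} and \ref{main3} hold for all complex $q\neq1$ and $p\ne q$ which generate a torsion-free subgroup of $\C^\times$. This includes the values with rational $\beta$ used in lattice models; roots of unity are not treated. We take $\W_{q,p}(\g)$ to be a commutant, in the sense made precise in Sect.~\ref{defs}. For $\sw_N$ we show that the currents of \cite{FF} generate a dense subalgebra of it. We do not construct generating currents in the other types; on that problem see \cite{As}.

\subsection{}
The reflection operator comes from Liouville theory \cite{ZZ}. Its braid relations were proved in \cite{MO} in type $A$ and in \cite{BFN} in simply-laced types. Difference equations attached to affine root systems are due to Cherednik \cite{C}. For classical $\g$ and zero step, our translation operators are among the KZ integrals of motion of \cite{LV}.

That connection matrices of difference equations are $R$--matrices of a more deformed kind is known from \cite{IFR,TV}. Our results are analogues of the theorems of Gautam and Toledano Laredo \cite{GT} on Yangians and quantum loop algebras. The closest earlier result on the algebras themselves is the homomorphism, over formal parameters, from the quantum toroidal algebra of $\mathfrak{gl}_1$ to the affine Yangian \cite{Ts,BT}, which concerns type $A$. We use no Yangians or toroidal algebras. Our main tool is a functional equation which follows from the braid relations.

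\subsection{}
In Sect.~2 we recall what we need about the ordinary $\W$--algebras, and in Sect.~3 we define the two sides of \eqref{iso}. In Sect.~4 we solve the difference equations and reduce their connection matrices to rank one. We compute these matrices in Sect.~5, first for $\sw_2$ and then in general. Sect.~6 contains the proof of \eqref{iso}, and Sect.~7 the results on representations.

\section{Ordinary $\W$--algebras.}

Throughout, $\e(x)=\exp(2\pi\sqrt{-1}\,x)$, $\ep=(\ep_1,\ep_2)\in\C^2$, and
$$\hbar=\ep_1+\ep_2,\quad \beta=-\ep_2/\ep_1,\quad q=q_1=\e(\ep_1),\quad q_2=\e(\ep_2),\quad p=\ka^2,\quad\ka=\e(\hbar/2).$$
The word {\em generic} means outside a countable union of proper analytic subsets. Fock spaces are graded, $F=\bigoplus F^d$, with degree operator $N$, vacuum vector $v$ and vacuum covector $v^*$.

\subsection{The case of $\sw_2$.}
Let $[b[n],b[m]]=-2n\ep_1\ep_2\delta_{n,-m}$, and let $F_u=\C[b[-1],b[-2],\ldots]$ be the Fock module with $b[0]=u$. The operators
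\begin{equation}\label{vir}
L[n]=\frac14\sum_k:b[k]b[n-k]:-\frac{n\hbar}2\,b[n]
\end{equation}
span, up to normalization, a Virasoro algebra of central charge $1-6(1-\beta)^2/\beta$. Put $u_{r,s}=r\ep_1+s\ep_2$. In sums and products $r,s$ run over positive integers.

We use two standard facts, see \cite{TK}. First, the determinant of the vectors $L[-n_1]\cdots L[-n_k]v\in F^d_u$, $n_1\ge\ldots\ge n_k>0$, is a non-zero number times $\prod_{rs\le d}(u+u_{r,s})^{\dim F^{d-rs}}$. Second, for generic $\ep$ and $r,s\geq1$ there are homomorphisms
\begin{equation}\label{scr}
Q_{r,s}:F_{u_{-r,s}}\hookrightarrow F_{u_{r,s}},\qquad
Q^*_{r,s}:F_{-u_{r,s}}\twoheadrightarrow F_{u_{r,-s}}
\end{equation}
of degrees $rs$ and $-rs$, unique up to scalars. They are $r$--fold integrals of a screening current, and we call them the {\em screening charges}.

The {\em reflection operator} $R(u):F_u\to F_{-u}$ is the homomorphism fixing $v$. Composing \eqref{scr} with it gives the charges of the other screening current. Write $R(u)=\sigma\R(u)$, where $\sigma$ is the automorphism $b[-n]\mapsto-b[-n]$. Then $\R(u)$ intertwines \eqref{vir} with the same operator in which the last term has the opposite sign. Hence $\R=1$ if $\hbar=0$, and
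\begin{gather}
\R(u)^{-1}=\sigma\R(-u)\sigma,\qquad \R(u)=1-\frac{2\hbar N}{u}+O(u^{-2}),\label{asym}\\
\det\R(u)|_{F^d}=\prod_{rs\le d}\Big(\frac{u-u_{r,s}}{u+u_{r,s}}\Big)^{\dim F^{d-rs}}.\label{detR}
\end{gather}
On $F^d$ the operators $\R^{\pm1}$ are rational in $(u,\ep)$ and regular away from $u=\pm u_{r,s}$, $rs\le d$.

\subsection{General case.}
Let $\al_i$, $i\in I=\{1,\ldots,\ell\}$, be the simple roots of $\g$, and let $\theta$ be the highest root. Normalize the inner product so that $d_\al=(\al,\al)/2$ equals $1$ for short roots. The affine roots are the functions $\ga=\al+n$ on $\h$, $n\in\Z$; we write $\bar\ga=\al$. The simple ones are indexed by $\wh I=I\cup\{0\}$, with $\al_0=1-\theta$. Let $\wh W=W\ltimes Q^\vee$ and $\wt W=W\ltimes P^\vee$ be the affine and the extended affine Weyl groups.

Let $F_\la$, $\la\in\h$, be the Fock module of the Heisenberg algebra
$$[\al[n],\al'[m]]=-n\ep_1\ep_2(\al,\al')\delta_{n,-m},\qquad \al[0]=\al(\la),\qquad\al,\al'\in\h^*.$$
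Its underlying space $F=\operatorname{Sym}(\bigoplus_{n>0}\h^*[-n])$ does not depend on $\la$. An affine root $\ga$ defines a boson $b[n]=\bar\ga[n]$, $n\neq0$, $b[0]=\ga(\la)$, with parameters $(d_{\bar\ga}\ep_1,\ep_2)$. We denote the corresponding quantities by $u^\ga_{r,s}$, $\hbar_\ga$, $N_\ga$, $\R_\ga(\la)$.

For $i\in\wh I$, the space $F$ is the tensor product of the Fock spaces of the boson $\al_i$ and of its orthogonal complement. A rank one homomorphism $Q:F_{u'}\to F_u$, acting on the first factor, gives maps
\begin{equation}\label{Qi}
Q_i:F_{\la'}\to F_\la,\qquad\al_i(\la)=u,\quad\al_i(\la')=u',\quad\la-\la'\in\C\bar\al_i^\vee.
\end{equation}
This defines the $i$th screening charges and $R_i(\la):F_\la\to F_{s_i\la}$.

Let $w=\tau s_{i_k}\cdots s_{i_1}$ be a reduced expression in $\wt W$, where $\tau$ has length zero. Composing the $R_i$ and the linear part of $\tau$, we obtain
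\begin{equation}\label{Rw}
R_w(\la)=\bar w\,\R_{\ga_k}(\la)\cdots\R_{\ga_1}(\la):F_\la\to F_{w\la}.
\end{equation}
Here $\bar w$ is the linear part of $w$, and $\ga_1,\ldots,\ga_k$ are the positive roots which $w$ makes negative. We will often use the following consequence: {\em if $\ga>0$ and $w\ga>0$, then $R_w^{\pm1}$ is regular at the generic points of the hyperplanes $\ga(\la)=\pm u^\ga_{r,s}$ in $\h\times\C^2$.}

A proper subset $K\subset\wh I$ defines a finite Weyl group $W_K$, a set $\Delta_K^+$ of positive roots, and a reductive Lie algebra with Cartan subalgebra $\h$. Its ordinary $\W$--algebra is the tensor product of the $\W$--algebras of the simple factors and the Heisenberg algebra of the center. It acts on $F_\la$ by the Miura transformation, the origin of $\h$ being moved to a fixed point of $W_K$. By \cite{FF2} and \cite[Ch.~15]{FB}, it has generating fields $W^1,\ldots,W^\ell$ with the following properties.
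\begin{itemize}
\item The Fourier coefficients $W^j[n]$ act polynomially in $\la$, and regularly in $\ep$ for $\ep_1\ep_2\ne0$. Their leading terms in $\la$ are $P_j(\la)$ for $n=0$ and $dP_j(\la)[n]$ for $n\neq0$, where the $P_j$ are basic invariants of $W_K$.
\item For generic $\ep$ and $i\in K$, the fields are expressed through the Virasoro algebra of $\al_i$ and the orthogonal bosons. So they commute with the maps \eqref{Qi}.
\end{itemize}
We denote by $\W_K$ the algebra generated by the $W^j[n]$. Thus $\W_I=\W_\beta(\g)$.

Let $U_k$ and $U'_k$ be the ordered monomials of degrees $d$ and $-d$ in the negative and in the positive modes, respectively. Let $\Phi_d(\la)$ be the square matrix with columns $U_kv$, and $\Phi'_d(\la)$ the one with rows $v^*U'_k$. The following is a form of the well-known Kac determinant formula.

\begin{lem}\label{det}
Up to factors independent of $\la$ and invertible for $\ep_1\ep_2\neq0$, the determinants of $\Phi_d$ and $\Phi_d'$ are
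$$\prod_{\ga\in\Delta^+_K}\prod_{rs\le d}\big(\ga(\la)\pm u^\ga_{r,s}\big)^{\dim F^{d-rs}},$$
with the upper sign for $\Phi_d$.
\end{lem}

\noindent{\em Proof.} The leading term of $\det\Phi_d$ in $\la$ is the Jacobian of the $P_j$ raised to the power $m_d=\sum_{rs\le d}\dim F^{d-rs}$. The Jacobian is a non-zero multiple of $\prod\bar\ga$. So it is enough to prove divisibility for generic $\ep$. Choose $w\in W_K$ such that $w\ga$ is simple. We have $\Phi_d(w\la)=R_w(\la)\Phi_d(\la)$, and on the hyperplane $\ga(\la)=-u^\ga_{r,s}$ this matrix is annihilated by $Q^*_{r,s}$. Hence its corank there is at least $\dim F^{d-rs}$. For $\Phi'_d$ use $Q_{r,s}$.\qed

\medskip
In particular, $v$ generates $F_\la$ for generic $\la$. Taking $K$ with two elements, we see that the $R_i$ satisfy the braid relations. Thus $R_w$ depends only on $w$, and $R_{ww'}(\la)=R_w(w'\la)R_{w'}(\la)$. The lemma also shows that
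\begin{equation}\label{exact}
\operatorname{Im}Q_{r,s}=\operatorname{Ker}\Phi',\qquad\operatorname{Ker}Q^*_{r,s}=\operatorname{Im}\Phi
\end{equation}
at the generic points of the hyperplanes $\al_i=u^{\al_i}_{r,s}$ and $\al_i=-u^{\al_i}_{r,s}$, respectively.

\begin{lem}\label{transport}
Let $w\in\wt W$ and $w\al_i=\al_j$, and let $Q$ be one of the charges \eqref{scr}. Then $R_w(\la)Q_i$ is a non-zero multiple of $Q_jR_w(\la')$, for generic $\ep$ and generic $\la$ in \eqref{Qi}.
\end{lem}

\noindent{\em Proof.} This is clear if $w$ has length zero. Otherwise choose $k$ with $w\al_k<0$. Then $ws_i=s_jw$ makes both $\al_i$ and $\al_k$ negative. Hence $K=\{i,k\}$ is of finite type and $w=w'(w_Ks_i)$, where $w_K$ is the longest element of $W_K$ and $w'$ is shorter than $w$. The element $w_Ks_i$ takes $\al_i$ to a simple root. By induction we may therefore assume that $w\in W_K$.

Both maps are then homomorphisms of $\W_K$--modules. By \eqref{exact}, they are injections with the same image, or surjections with the same kernel. So they differ by a graded automorphism of the source or of the target, respectively. By Lemma \ref{det} that module is generated by $v$, and the automorphism is a scalar.\qed

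\section{The algebras $\W_{q,p}(\g)$ and $\W_\beta(\wh\g)$.}\label{defs}

\subsection{Deformed Heisenberg algebra.}
Let $C_{ij}=\al_j(\al_i^\vee)$, $d_i=d_{\al_i}$, $\ka_i=\e(\hbar_{\al_i}/2)$ and $p_i=\ka_i^2$. The deformed Cartan matrix of \cite{FR} is
$$C_{ii}(n)=\ka_i^n+\ka_i^{-n},\qquad C_{ij}(n)=\frac{\sin(\pi nC_{ij}\ep_1)}{\sin(\pi n\ep_1)},\quad i\ne j.$$
Let $F^q$ be the ring of polynomials in $x_i[n]$, $i\in I$, $n>0$, and let $\xi_i[n]$ be the derivations with
\begin{equation}\label{gram}
\xi_i[n](x_j[m])=\ka_i^nC_{ij}(n)\,\delta_{n,m}.
\end{equation}
The operators
\begin{equation}\label{ai}
a_i[-n]=x_i[n],\qquad a_i[n]=-\frac1n(1-q_1^{-d_in})(1-q_2^{-n})\,\xi_i[n]
\end{equation}
satisfy the relations of \cite{FR}, whose $q^2$ and $t^{-2}$ are our $q_1$ and $q_2$. For simply-laced $\g$ these are the relations of \cite{FF}.

For $\sw_2$ put
$$A(z)=\;:\exp\sum_{n\neq0}a[n]z^{-n}:,\qquad\Lambda(z)^{\pm1}=\;:\exp\Big(\pm\sum_{n\ne0}\frac{a[n]z^{-n}}{\ka^n+\ka^{-n}}\Big):.$$
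The deformed Virasoro algebra \cite{SKAO} acts on $F^q_u=F^q$ by
\begin{equation}\label{T}
T_u(z)=\e(u/2)\Lambda(\ka z)+\e(-u/2)\Lambda(z/\ka)^{-1}.
\end{equation}
For generic parameters there is a unique homomorphism $R^q(u):F^q_u\to F^q_{-u}$ fixing $v$. There are also screening charges $Q^q$, with the same momenta and degrees as in \eqref{scr}, unique up to scalars \cite{SKAO,BP}. Since $T_{u+1}=-T_u$, they remain homomorphisms when the same integer is added to both momenta. We count these translates as screening charges too. For general $\g$ we define $R_i^q$ and $Q_i^q$, $i\in I$, as in \eqref{Qi}, using the boson $(x_i,\xi_i)$.

\subsection{Definition of the algebras.}
Fix a point $\ep^0$ such that
\begin{equation}\label{star}
\ep^0_1\ep^0_2\neq0,\qquad\Q\cap(\Q\ep^0_1+\Q\ep^0_2)=0.
\end{equation}
The numbers $q_1,q_2$ have such logarithms if and only if they differ from $1$ and generate a torsion-free group.

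A {\em family} of degree $n$ is a collection of operators $X_d(\la,\ep):F^d\to F^{d+n}$, $d\geq0$, each of which is a germ of a holomorphic function along $\h\times\{\ep^0\}$. It {\em commutes} with a map $Q:F_{\la'}\to F_\la$ as in \eqref{Qi} if $X(\la)Q=QX(\la')$ for generic $\ep$. We use the same terms for $F^q$.

Let $\wh{\mathbf W}$ be the span of the families on $F$ which commute with the reflection operators and screening charges for all $i\in\wh I$. Let $\mathbf W^q$ be the span of the $Q^\vee$--periodic families on $F^q$ which commute with the deformed reflection operators and screening charges for all $i\in I$. We define $\W_\beta(\wh\g)$ and $\W_{q,p}(\g)$ as the algebras of their values at $\ep=\ep^0$. So for rational $\beta$ the commutant is understood as a limit from generic $\beta$, as it is for ordinary $\W$--algebras.

\section{The difference equations.}

\subsection{The canonical solution.}
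For $\mu\in P^\vee$ let $Z_\mu(\la):F_\la\to F_{\la-\mu}$ be the operator \eqref{Rw} of the translation by $-\mu$. If $\mu$ is dominant, it is an ordered product of the $\R_{n-\al}$ with $\al>0$ and $1\le n\le\al(\mu)$. Our system is
\begin{equation}\label{qkz}
J(\la-\mu)Z_\mu(\la)=J(\la),\qquad\mu\in P^\vee.
\end{equation}

\begin{lem}\label{prod}
Let $X_k,L_k$, $k\ge m$, be matrices such that $\|L_k\|\le\eta/k$ and $\|X_k-\exp(-L_k)\|\le c/k^2$. Assume that $\eta<1/4$, or that the $L_k$ are scalars. Put $E_n=\exp(-L_n)\cdots\exp(-L_m)$. Then $E_n^{-1}X_n\cdots X_m$ converges to a limit $1+O(1/m)$, uniformly for given $c$ and $\eta$.
\end{lem}

\noindent{\em Proof.} This is the ordered product of the matrices $E_k^{-1}X_kE_{k-1}=1+O((k/m)^{2\eta}k^{-2})$. In the scalar case the factor $(k/m)^{2\eta}$ is absent.\qed

\medskip
Put $\Omega_\al=2\hbar_\al N_\al$ and $\Omega=\sum_{\al>0}\Omega_\al$. By $W$--invariance, $\Omega$ is a multiple of $N$. Define $\rho\in P^\vee$ by $\al_i(\rho)=1$, $i\in I$. By \eqref{asym}, $Z_\rho(\la-k\rho)=1-\Omega/k+O(k^{-2})$. Hence the limit
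\begin{equation}\label{J}
J(\la)=\lim_{m\to\infty}m^\Omega Z_{m\rho}(\la)
\end{equation}
exists on each $F^d$. The operators $J^{\pm1}$ are meromorphic on $\h\times\C^2$, with poles only on the hyperplanes
\begin{equation}\label{poles}
n-\al(\la)=\pm u^\al_{r,s},\qquad\al>0,\quad n\ge1,\quad rs\le d.
\end{equation}
We have $Z_{m\rho}(\la-\mu)Z_\mu(\la)=Z_\mu(\la-m\rho)Z_{m\rho}(\la)$ and $Z_\mu(\la-m\rho)\to1$. Therefore $J$ satisfies \eqref{qkz}. It follows that $J(\la-m\rho)m^{-\Omega}\to1$. The {\em connection matrices}
$$M_i(\la)=J(s_i\la)R_i(\la)J(\la)^{-1},\qquad i\in I,$$
inherit the braid relations from the $R_i$.

For $\sw_2$ we write $j(u)$ and $M(u)$. By \eqref{asym},
\begin{align}
j(u)&=\lim m^{2\hbar N}\R(u-m)^{-1}\cdots\R(u-1)^{-1},\notag\\
M(u)&=\sigma\lim\R(u+m)\R(u+m-1)\cdots\R(u-m).\label{M}
\end{align}
Thus $M(u)$ has period $1$. We have $\R(u)=(\frac{u-\hbar}{u+\hbar})^N(1+O(u^{-2}))$, and $\sin\pi(u-\hbar)/\sin\pi(u+\hbar)$ tends to $p$ as $\operatorname{Im}u\to+\infty$. Hence there is a convergent expansion in $\e(u)$,
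\begin{equation}\label{BY}
M(u)=B\,(1+\e(u)Y+\ldots),\qquad B=\sigma p^N,
\end{equation}
whose coefficients are entire in $\ep$. For a homomorphism $Q:F_{u'}\to F_u$ put $\wt Q=j(u)Qj(u')^{-1}$, so that $\wt R=M$.

\subsection{Reduction to rank one.}
Fix $D$. We work on $F^{\le D}$, and call $\ep$ {\em small} if it lies in a sufficiently small neighborhood of $0$ depending on $D$. In particular, we require $\eta=\sum_{\al>0}\|\Omega_\al\|<1/4$. Let $\mathcal G=\prod_{n\le D}GL(\h^*[-n])$ be the group of linear changes of variables. It is closed in $GL(F^{\le D})$, and the $\Omega_\al$ lie in its Lie algebra.

\begin{prop}\label{reduction}
For small $\ep$ and $i\in I$ there is $G_i\in\mathcal G$, independent of $\la$, holomorphic in $\ep$ and equal to $1$ at $\ep=0$, such that
$$M_i(\la)=G_iM(\al_i(\la))G_i^{-1}.$$
For a screening charge $Q$ and generic parameters, $J(\la)Q_iJ(\la')^{-1}$ is a multiple of $G_i\wt QG_i^{-1}$. Here $M$ and $\wt Q$ act on the boson $\al_i$.
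\end{prop}

\noindent{\em Proof.} Let $\nu=\rho-\omega_i^\vee$. The only positive root vanishing on $\nu$ is $\al_i$. Put $\Omega'=\Omega-\Omega_{\al_i}$. By Lemma \ref{prod} the limit
$$J^\perp(\la)=\lim_{k\to\infty}k^{\Omega'}Z_{k\nu}(\la)$$
exists. Conjugation by $k^{\Omega'}$ multiplies a homogeneous operator in the boson $\al_i$ by a scalar, which is $1$ in degree zero. Translations along $\nu$ fix $\al_i$ and commute with $s_i$. Hence $J^\perp$ commutes with $R_i$. By Lemma \ref{transport}, it commutes with the charges $Q_i$ up to scalars. So it remains to prove that $J=G_iJ'$, where $J'(\la)=j(\al_i(\la))J^\perp(\la)$.

We have $Z_{k\nu}(\la-\rho)Z_\rho(\la)=Z_\rho(\la-k\nu)Z_{k\nu}(\la)$ and
$$k^{\Omega'}Z_\rho(\la-k\nu)k^{-\Omega'}=\R(\al_i(\la)-1)^{-1}+O(k^{2\eta-1}).$$
Therefore $J'$ satisfies \eqref{qkz} for $\mu=\rho$, and
\begin{equation}\label{ratio}
J'(\la)J(\la)^{-1}=\lim_{m\to\infty}J'(\la-m\rho)\,m^{-\Omega}.
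\end{equation}
Apply Lemma \ref{prod} to
$$X_{m+k}=Z_\nu(\la-m\rho-k\nu),\qquad L_{m+k}=\sum_{\al>0}\frac{\al(\nu)\,\Omega_\al}{\al(m\rho+k\nu)},\qquad k\geq0.$$
It gives $J^\perp(\la-m\rho)=G^{(m)}(1+O(1/m))$, where $G^{(m)}=\lim_k k^{\Omega'}E_{m+k}$ lies in $\mathcal G$ and does not depend on $\la$. Also $j(\al_i(\la)-m)=(1+o(1))m^{\Omega_{\al_i}}$. Since $m^{-\Omega}$ is scalar in each degree, \eqref{ratio} equals $\lim m^{\Omega_{\al_i}}G^{(m)}m^{-\Omega}$. This is an element $G_i^{-1}$ of $\mathcal G$ independent of $\la$. It is holomorphic in $\ep$ because $J$ and $J'$ are, and at $\ep=0$ we have $J=J'=1$.\qed

\section{The connection matrices.}

\subsection{Consequences of the braid relations.}
Let $\ep$ be small. Put $x_i[n]=G_i(\al_i[-n])$. Let $\xi_i[n]$ be the derivation which takes $x_i[n]$ to $1+p_i^n$, and kills $G_i(\al_i^\perp[-n])$ and the variables of other degrees. By Proposition \ref{reduction},
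$$M_i(\la)=B_i\big(1+\e(\al_i(\la))Y_i+\ldots\big).$$
Here $B_i\in\mathcal G$ acts on $\h^*[-n]$ by $x\mapsto x-\xi_i[n](x)x_i[n]$, and $Y_i$ is the operator $Y$ written in the boson $(x_i,\xi_i)$.

\begin{lem}\label{rels}
If $i\neq j$ are not adjacent, then $\xi_i[n](x_j[n])=0$. If they are adjacent and $d_i\geq d_j$, then
\begin{gather}
\xi_i[n](x_j[n])\cdot\xi_j[n](x_i[n])=(\ka_i\ka_j)^nC_{ij}(n)C_{ji}(n),\label{product}\\
[Y_i,Y_j]=B_i^{-1}Y_jB_i-B_iY_jB_i^{-1}.\label{YY}
\end{gather}
\end{lem}

\noindent{\em Proof.} Expand the braid relation in $\zeta_i=\e(\al_i(\la))$ and $\zeta_j=\e(\al_j(\la))$. The constant term says that $B_i,B_j$ satisfy the braid relation. This proves the first assertion.

Let $m\geq3$ be the order of $s_is_j$. The operators $B_i,B_j$ act irreducibly on the plane spanned by $x_i[n],x_j[n]$, because they do so at $\ep=0$. So the central element $(B_iB_j)^m$ is a scalar there. By continuity, the eigenvalues of $B_iB_j$ on the plane are $(\ka_i\ka_j)^n\e(\pm1/m)$. Computing the trace, we find that the left hand side of \eqref{product} is $p_i^n+p_j^n+2(\ka_i\ka_j)^n\cos(2\pi/m)$. For $m=3,4,6$ this equals the right hand side.

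Now move all the $B$'s to the left in the braid relation and cancel them. Each side becomes a product over the positive roots of the rank two system, and the two orders are opposite:
$$(1+\zeta_jY_j')\cdots(1+\zeta_i\zeta_jB_i^{-1}Y_jB_i)(1+\zeta_iY_i)=(1+\zeta_iY_i')(1+\zeta_i\zeta_jY')\cdots(1+\zeta_jY_j),$$
modulo $\zeta_i^2$ and $\zeta_j^2$. The two reduced words have the form $s_lws_i$ and $s_ks_lw$. Hence $Y'=B_w^{-1}Y_lB_w$ and $Y_j'=B_i^{-1}Y'B_i$. The linear terms give $Y_i'=Y_i$ and $Y'_j=Y_j$. The coefficient of $\zeta_i\zeta_j$ then gives \eqref{YY}.\qed

\subsection{The case of $\sw_2$.}

\begin{prop}\label{sl2}
There are meromorphic functions $c_n(\ep)$, holomorphic and non-zero at $\ep=0$, with the following property. Identify $F$ with $F^q$ by $x[n]=c_nb[-n]$. Then
\begin{equation}\label{Y}
Y=\chi\,(A[0]-1),\qquad\chi=\frac{1-p}{(1-q_1)(1-q_2)},
\end{equation}
where $A[0]$ is the constant term of $A(z)$. Moreover, $M(u)=R^q(u)$, and $\wt Q$ is a multiple of $Q^q$ for each screening charge $Q$ and generic $\ep$.
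\end{prop}

\noindent{\em Proof.} We use the braid relation of $\sw_3$. All identities below are considered in bounded degree for small $\ep$.

\smallskip
{\em Step 1: a functional equation.} Start with $x[n]=b[-n]$ and $\xi[n]=(1+p^n)\partial/\partial x[n]$. Write $Y=y(x,\xi)$ in normally ordered form. Then $y=\sum_{d\geq1}y_d$, where $y_d$ has degree $d$ both in $x$ and in $\xi$.

For $\sw_3$, the symmetry of the diagram gives $\xi_1[n](x_2[n])=\xi_2[n](x_1[n])$. This number is $-1$ at $\ep=0$, so by \eqref{product} it is $-\ka^n$. Denote by $\ka x$ the sequence $(\ka^nx[n])$. Then \eqref{YY} reads
\begin{multline}\label{FE}
y(x_2+\ka^{-1}x_1,\xi_2+\ka\xi_1)-y(x_2+\ka x_1,\xi_2+\ka^{-1}\xi_1)\\
=y(x_1,\xi_1-\ka\partial_{x_2})\,y(x_2,\xi_2)-y(x_2,\xi_2-\ka\partial_{x_1})\,y(x_1,\xi_1),
\end{multline}
where $x_1,x_2,\xi_1,\xi_2$ are now commuting variables.

The operator \eqref{Y} also solves this equation. Indeed, the contraction of $A_1(z)A_2(w)$ is
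$$1+\chi^{-1}\Big(\frac1{1-w/\ka z}-\frac1{1-\ka w/z}\Big),$$
which is symmetric in $z$ and $w$. Hence $\chi[A_1[0],A_2[0]]$ is the constant term of $:A_1(w/\ka)A_2(w):-:A_1(\ka w)A_2(w):$. On the other hand,
\begin{equation}\label{BA}
B_1^{\pm1}A_2(w)B_1^{\mp1}=\;:A_1(\ka^{\pm1}w)A_2(w):.
\end{equation}

\smallskip
{\em Step 2: $y_d$ has rank one.} Modulo $\ep_1\ep_2$ the positive modes act by zero. So $\R(u)$ becomes an automorphism of the polynomial ring, which by \eqref{vir} takes $(u+b)^2+2\hbar z\partial_zb$ to $(u+b)^2-2\hbar z\partial_zb$, where $b=\sum_{n>0}b[-n]z^n$. To first order in $\ep$ it adds $-2\hbar z\partial_zb/(u+b)$ to $b$. By \eqref{M}, $\sigma M(u)$ adds $-2\pi\hbar\cot\pi(u+b)\,z\partial_zb$. Since $Y=0$ for $\hbar=0$, the operator $Y/\hbar$ is holomorphic. Expanding the cotangent, we find that at $\ep=0$ it is the derivation
\begin{equation}\label{classical}
b\mapsto2z\partial_z\e(b).
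\end{equation}

Set $x_2=\xi_1=0$ in \eqref{FE}. The result says that the operator
$$\Pi_d=y_d(x,-\partial_x)/(p^{-d}-1)$$
on $F^d$ is idempotent. It is holomorphic near $\ep=0$, and by \eqref{classical} it has rank one at $\ep=0$. Hence it has rank one for small $\ep$, and $y_d=g_d(x)f_d(\xi)$. By \eqref{classical} we can normalize $g_d$ so that $x[1]^d$ has coefficient $1/d!$. Put $g_0=1$.

Now set only $\xi_1=0$ in \eqref{FE}. We see that the part of $g_d(x_1+x_2)$ of degree $m$ in $x_1$ is divisible by $g_m(x_1)$. By symmetry and the normalization, it equals $g_m(x_1)g_{d-m}(x_2)$. Therefore
$$\sum_dg_dz^d=\exp\sum_nc_nx[n]z^n.$$
The $c_n$ are ratios of coefficients of $y$, so they are meromorphic on $\C^2$. By \eqref{classical} they do not vanish at $0$. Replace $x[n],\xi[n]$ by $c_nx[n],c_n^{-1}\xi[n]$. This does not change \eqref{FE}, and now the $g_d$ are the same as for \eqref{Y}.

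\smallskip
{\em Step 3: uniqueness of $f_d$.} Let $0<m,k<d$. Take the part of \eqref{FE} of degrees $m,d-m,k,d-k$ in $x_1,x_2,\xi_1,\xi_2$. The left hand side is
$$(\ka^{k-m}-\ka^{m-k})\,g_m(x_1)g_{d-m}(x_2)$$
times the part of $f_d(\xi_1+\xi_2)$ of degree $k$ in $\xi_1$. The right hand side involves only $y_1,\ldots,y_{d-1}$. If $d\geq3$, we can choose $m\neq k$ for each $k$. So the lower terms determine $f_d$ up to a multiple of $\xi[d]$. The condition $\operatorname{tr}\Pi_d=1$ fixes this multiple. It also fixes $f_1$.

Write $f_2=c'\xi[2]+c''\xi[1]^2$. The condition $\operatorname{tr}\Pi_2=1$ is $c''-c'=p^{-2}-1$. Formulas \eqref{detR} and \eqref{M} give the trace of $Y$ on $F^2$:
$$2(p-p^{-1})+c'(1+p^2)+c''(1+p)^2=p(1+q_1+q_2)-p^{-1}(1+q_1^{-1}+q_2^{-1}).$$
These two equations give $c''=(1-p)(1-q_1)(1-q_2)/2p^2$, which is the value for \eqref{Y}. This proves \eqref{Y}.

\smallskip
{\em Step 4: the current $T(z)$.} Let $Q:F_{u'}\to F_u$ be a reflection operator or a screening charge, and put $\wt Q_i=G_i\wt QG_i^{-1}$. In $\sw_3$ the element $w=s_1s_2$ takes $\al_1$ to $\al_2$. Let $M_w(\la)=M_1(s_2\la)M_2(\la)$. By the braid relation, or by Lemma \ref{transport} and Proposition \ref{reduction}, the operators $M_w(\la)\wt Q_1$ and $\wt Q_2M_w(\la')$ are proportional.

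Expand them in $t=\e(\al_2(\la)+\al_1(\la)/2)$, which is the same for $\la$ and $\la'$. The proof of Lemma \ref{rels} shows that $B_2^{-1}Y_1B_2=B_1Y_2B_1^{-1}$. Hence
$$M_w(\la)=B_1B_2(1+tH(u)+\ldots),\qquad H(u)=\e(u/2)B_1Y_2B_1^{-1}+\e(-u/2)Y_2.$$
The first two terms of the expansion give $H(u)\wt Q_1=\wt Q_1(H(u')+\mathrm{const})$.

Write $A_2(z)=\Lambda(z)^{-1}V(z)$, where $\Lambda$ is built from the first boson and $V$ from its orthogonal complement. By \eqref{BA}, $B_1A_2(z)B_1^{-1}=\Lambda(pz)V(z)$. So, up to an additive constant, $H(u)$ is the constant term of $\chi V(z)T_u(\ka z)$.

Take matrix elements in the orthogonal boson. Those between the vacuum and a variable of degree $n$ show that $\wt Q$ intertwines the Fourier coefficients $T[\pm n]$. The difference of the diagonal elements in degrees $1$ and $0$ shows the same for $T[0]$. These identities are meromorphic in $\ep$, so they hold in all degrees for generic $\ep$. The proposition follows from the uniqueness of $R^q$ and $Q^q$.\qed

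\subsection{General case.}

\begin{thm}\label{main1}
Let $\g$ be a simple Lie algebra. There is a graded linear change of variables $g(\ep):F\to F^q$, meromorphic on $\C^2$, such that $\Psi(\la)=gJ(\la)$ satisfies
$$\Psi(s_i\la)R_i(\la)=R_i^q(\la)\Psi(\la),\qquad i\in I.$$
For each charge $Q$ in \eqref{scr} and generic parameters, $\Psi(\la)Q_i$ is a non-zero multiple of $Q_i^q\Psi(\la')$. Given a point $\ep^0$ satisfying \eqref{star}, one can choose $g$ to be holomorphic and invertible at $\ep^0$.
\end{thm}

\noindent{\em Proof.} First let $\ep$ be small. Rescale each boson $(x_i,\xi_i)$ as in Proposition \ref{sl2}. By Propositions \ref{reduction} and \ref{sl2} we only have to obtain \eqref{gram}. We are still free to replace $x_i[n],\xi_i[n]$ by $t^nx_i[n],t^{-n}\xi_i[n]$.

Let $i,j$ be adjacent with $d_i\ge d_j$, and put $k_n=-\xi_i[n](x_j[n])$. Set $x_j=\xi_i=0$ in the normally ordered form of \eqref{YY}. We find that $g_d(k_1x[1],k_2x[2],\ldots)$ is proportional to $g_d(x)$. Hence $k_d=k_1^d$. The Dynkin diagram is a tree, so we can use our freedom to make $k_1=\ka_i$ on every edge. Then \eqref{gram} follows from Lemma \ref{rels}. This defines $g$ for small $\ep$. It takes $B_i$ and $Y_i$ to the operators $B_i^q$ and $Y_i^q$ given by the same formulas on $F^q$.

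Next we show that the $B^q_i$ act irreducibly on the span of the $x_j[n]$ at $\ep^0$. Let $h$ be the Coxeter number. The element $(B_1\cdots B_\ell)^h$ is central in the braid group, hence scalar for small $\ep$. Therefore the eigenvalues of $B^q_1\cdots B^q_\ell$ are
$$\e\Big(\frac mh+\frac n\ell\sum_i\hbar_{\al_i}\Big),$$
where $m$ runs over the exponents of $\g$, $0<m<h$. By analytic continuation this holds for all $\ep$. Under \eqref{star} no eigenvalue is $1$. So no non-zero vector is killed by all $\xi_i[n]$, and $C(n)$ is invertible. Also $C_{ij}(n)\ne0$ for adjacent $i,j$. Irreducibility follows.

We now continue $g$. By analytic continuation, $M_i(\la)$ depends only on $\e(\al_i(\la))$ for all $\ep$. By \eqref{poles}, $M_i(u\rho)^{\pm1}$ is holomorphic for large $\operatorname{Im}u$, locally uniformly in $\ep$. Hence $B_i^{\pm1}$ and $Y_i$ are entire in $\ep$.

On $\h^*[-n]$ the linear equations $\psi B_i=B_i^q\psi$ have a one-dimensional space of solutions for small $\ep$. So they have a non-zero solution $\psi_n$ which is meromorphic on $\C^2$. We choose it so that its entries are holomorphic and relatively prime at $\ep^0$. By irreducibility, near $\ep^0$ it is invertible wherever it is non-zero. Thus $\det\psi_n$ vanishes on no curve through $\ep^0$, and $\psi_n(\ep^0)$ is invertible.

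For small $\ep$, $g$ acts on $\h^*[-n]$ as $t_n\psi_n$ with scalar $t_n$. Multiplying $g$ by $t_1^{-N}$, we may assume that $t_1=1$. The monomials
$$x_i[n+1]\,\xi_i[n]\,\xi_i[1]\qquad\text{and}\qquad x_i[n]\,x_i[1]\,\xi_i[n+1]$$
occur in $Y_i^q/(1-p_i)$ with coefficients which are holomorphic and non-zero at $\ep^0$. In $\psi Y_i\psi^{-1}/(1-p_i)$ these coefficients are multiplied by $(t_n/t_{n+1})^{\pm1}$. Hence the $t_n$ are meromorphic on $\C^2$ and do not depend on $D$. They are holomorphic and non-zero at $\ep^0$, provided that $Y_i/(1-p_i)$ is holomorphic there for some $i$.

This is clear if some $p_i\neq1$ at $\ep^0$. Otherwise \eqref{star} implies that $\g$ is simply-laced and $\hbar=0$ at $\ep^0$. Then $Y_i$ vanishes on the line $\hbar=0$, and the claim again holds. The identities of the theorem extend from small $\ep$ by analytic continuation.\qed

\section{The isomorphism.}

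\begin{thm}\label{main2}
Assume \eqref{star}. The map $X\mapsto\wt X=\Psi X\Psi^{-1}$ is an isomorphism $\wh{\mathbf W}\to\mathbf W^q$. It induces an isomorphism of graded algebras $\W_\beta(\wh\g)\simeq\W_{q,p}(\g)$.
\end{thm}

\noindent{\em Proof.} For a meromorphic family $X$ and $w\in\wt W$ put
$$X^w(\la)=R_w(\la)^{-1}X(w\la)R_w(\la).$$
By \eqref{qkz} and Theorem \ref{main1}, $X$ is $\wh W$--invariant if and only if $\wt X$ is $Q^\vee$--periodic and commutes with the $R_i^q$. Assume this. Then $X^w$ depends only on the class of $w$ modulo $\wh W$. This class contains an element $\tau$ of length zero, and also a translation. So $X^w=X^\tau$, and $\wt{X^w}$ is a translate of $\wt X$ by a coweight. All such translates occur.

Let $X\in\wh{\mathbf W}$. Then all $X^\tau$ lie in $\wh{\mathbf W}$. For any $\la$, in bounded degree, the operators $\Psi^{\pm1}$ are holomorphic at $(\la-2m\rho,\ep^0)$ for large $m$. Since $\wt X$ is periodic, it is holomorphic at $(\la,\ep^0)$. By Theorem \ref{main1}, $\wt X$ and its translates commute with the deformed charges whose momenta are those in \eqref{scr}. Hence $\wt X\in\mathbf W^q$.

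Conversely, let $\wt X\in\mathbf W^q$. Then its translates lie in $\mathbf W^q$. So each $X^w$ has poles only on the hyperplanes \eqref{poles}, and commutes with the $i$th screening charges for $i\in I$. For a positive affine root $\ga$, choose $w\in\wt W$ and $i\in I$ with $w\ga=\al_i$. We have
$$X(\la)=R_w(\la)^{-1}X^{w^{-1}}(w\la)R_w(\la).$$
All three factors are regular at the generic points of $\ga(\la)=\pm u^\ga_{r,s}$. Thus $X$ has no poles. Taking $\ga=\al_0$ and applying Lemma \ref{transport}, we see that $X$ commutes with the zeroth screening charges. Hence $X\in\wh{\mathbf W}$.

Finally, $\Psi^{\pm1}$ is regular at $(\la,\ep^0)$ for generic $\la$. So $X$ vanishes at $\ep=\ep^0$ if and only if $\wt X$ does.\qed

\section{Representations.}

\subsection{Statement of the results.}
We keep the assumption \eqref{star}. Choose a $\Q$--linear map $\varphi:\C\to\Q$ with $\varphi(1)=1$ and $\varphi(\ep_1^0)=\varphi(\ep_2^0)=0$. It gives a $\wh W$--equivariant map $\varphi:\h\to\h_\Q$. For a rational point $o$ of the closed fundamental alcove put
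$$S=\varphi^{-1}(o),\qquad K=\{i\in\wh I:\al_i(o)=0\}.$$
Every $\wh W$--orbit in $\h$ meets exactly one such set $S$, and the intersection is a $W_K$--orbit. If $\la\in S$ and $\ga(\la)\in\Z\ep_1^0+\Z\ep_2^0$, then $\ga(o)=0$, so $\ga\in\pm\Delta_K^+$.

Both $\W_K$ and, by Theorem \ref{main2}, $\W_{q,p}(\g)$ act on $F_\la$ at $\ep=\ep^0$. If $0\notin K$ and $\la\in S$, then by \eqref{poles} the operator $\Psi(\la)$ is an isomorphism of $\W_{q,p}(\g)$--modules $F_\la\simeq F^q_\la$.

\begin{thm}\label{main3}
Let $\la_1,\ldots,\la_k\in S$ and $D\geq0$. Each element of one of the algebras $\W_{q,p}(\g)$ and $\W_K$ acts on $\bigoplus_jF^{\le D}_{\la_j}$ in the same way as some element of the other. Consequently, the two algebras have the same submodules in $\bigoplus_jF_{\la_j}$, and the same homomorphisms between subquotients.
\end{thm}

Let $L(\la)$ be the irreducible graded subquotient of $F^q_\la$ containing $v$.

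\begin{cor}
The module $L(\la)$ depends only on the orbit $\wh W\la$. For $\la\in S$, it carries an action of $\W_K$ which makes it the irreducible $\W_K$--module of highest weight $\la$, with the same grading.
\end{cor}

\noindent{\em Proof.} The module $L(\la)$ is determined by the functional $X\mapsto v^*X(\la)v$. This functional is $\wh W$--invariant and is not changed by $\Psi$. So we may replace $F^q_\la$ by $F_\la$ and apply Theorem \ref{main3}.\qed

\medskip
The characters of the irreducible $\W_K$--modules are known. Let $\Lambda$ be a weight of an affine Lie algebra whose classical part is antidominant. By \cite[Main Theorem 1]{Ar}, the corresponding irreducible module over the $\W$--algebra has the same expansion in Verma characters as the irreducible affine module of highest weight $\Lambda$. Our levels are non-critical, so the coefficients are given by Kazhdan--Lusztig polynomials. This determines the character of every $L(\la)$.

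\begin{rem}
Let $\ep^0$ and the coordinates of $\la$ be purely imaginary, as in the lattice models of \cite{LP,FJMOP}. Then we can take $K=I$. So $\Psi$ defines an action of the ordinary $\W$--algebra of $\g$, and in particular of the Virasoro algebra, on the deformed Fock modules and on their irreducible subquotients. Any resolution by such Fock modules over one algebra is a resolution over the other.

For other highest weights, $K$ need not be a subdiagram of the finite diagram. For example, the ordinary $\W$--algebras of types $A_2$, $B_4$ and $D_8$ occur for $G_2$, $F_4$ and $E_8$, respectively.\qed
\end{rem}

\subsection{Proof of Theorem \ref{main3}.}
A {\em local family} is a collection of holomorphic germs $X_d$ at all points of $S\times\{\ep^0\}$, which commutes with the reflection operators and screening charges for $i\in K$. Elements of $\W_K$ and of $\wh{\mathbf W}$ give local families. We also consider families defined only on $F^{\le d}$, and impose on them those relations which make sense.

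The eigenvalues of $W^1[0],\ldots,W^\ell[0]$ on $v$ are $W_K$--invariant and have leading terms $P_j$. So they are coordinates on $\h/W_K\simeq\C^\ell$. Let $f$ be a $W_K$--invariant collection of scalar germs at the points of $S\times\{\ep^0\}$. We view it as a collection of germs on $\C^\ell\times\{\ep^0\}$, equal to zero outside the image of $S$. On each $F^d_\la$ put
$$f(W[0])=\frac1{(2\pi\sqrt{-1})^\ell}\oint f(z,\ep)\,(z_1-W^1[0])^{-1}\cdots(z_\ell-W^\ell[0])^{-1}dz.$$
The integral is taken over small tori around the points of the product of the spectra of the $W^j[0]$ at $(\la,\ep^0)$. Adding tori around other points does not change it. Hence $f(W[0])$ commutes with homomorphisms of $\W_K$--modules, and is a local family. It acts on $v$ by $f$. At finitely many points and in bounded degree, its value is a polynomial in the $W^j[0]$. This value is zero if $f$ vanishes to high order on the products of the spectra.

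\begin{lem}\label{local}
Let $X$ be a local family of degree $n$, defined on $F^{\le d}$ and vanishing on $F^{<d}$. Then on $F^{\le d}$
$$X=\sum_{k,l}U_k\,f_{kl}(W[0])\,U'_l,\qquad (f_{kl})=\Phi_{d+n}^{-1}X_d(\Phi'_d)^{-1}.$$
\end{lem}

\noindent{\em Proof.} The matrix $(f_{kl})$ is $W_K$--invariant, and we only have to show that it is holomorphic. By Lemma \ref{det} and invariance, it is enough to consider a generic point of a hyperplane $\al_i=-u^{\al_i}_{r,s}$, $i\in K$. There $\Phi'_d$ is invertible. We have $Q^*_{r,s}X_d=X_{d-rs}Q^*_{r,s}=0$, so by \eqref{exact} the image of $X_d$ lies in that of $\Phi_{d+n}$. The order of vanishing of $\det\Phi_{d+n}$ equals its corank. Hence $\Phi_{d+n}^{-1}$ has at most a simple pole, and its residue kills this image.\qed

\medskip
By induction on $d$, every local family on $F^{\le d}$ is a finite sum of such expressions. In particular, it extends to all degrees. This also proves one half of the theorem: elements of $\W_{q,p}(\g)$ act as elements of $\W_K$. For the other half we have to approximate local families by global ones.

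First, a local family extends to the points of $\wh WS$, so as to satisfy all the relations of $\wh{\mathbf W}$. Indeed, let $w$ be the shortest element of $wW_K$. Then $R_w^{\pm1}$ is holomorphic along $S$, and we put $X(w\la)=R_w(\la)X(\la)R_w(\la)^{-1}$. If a $j$th screening charge is defined at $w\la$, then $w^{-1}\al_j\in\pm\Delta_K^+$. Since $w$ keeps $\Delta_K^+$ positive and $\al_j$ is simple, $w^{-1}\al_j$ is a simple root of $K$. So Lemma \ref{transport} applies. The proof of Theorem \ref{main2} is valid for such collections of germs, also in bounded degree. It turns them into germs satisfying the relations of $\mathbf W^q$.

Next, let $\mathcal E_d$ be the sheaf of operators $X_d$, of a fixed degree, which satisfy the relations of $\mathbf W^q$ with $X_0=\ldots=X_{d-1}=0$. We regard it as a sheaf near $\h/\wh W\times\{\ep^0\}$. It is coherent: the torus $\h/Q^\vee$ is finite over $\h/\wh W\simeq\C^\ell$, and on it we impose finitely many linear equations, some of them along hypersurfaces. The set $\C^\ell\times\{\ep^0\}$ has a basis of Stein neighborhoods \cite{Siu}. By Cartan's theorem B, $\mathcal E_d$ has no first cohomology on this set, and it has global sections with prescribed jets at finitely many points.

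Consider a global family on $F^{<d}$ satisfying the relations of $\mathbf W^q$. We have shown that it extends to degree $d$ near each point of $\h/\wh W$. Its extensions thus form a torsor under $\mathcal E_d$, and a global extension exists. Repeating this, we see that every global section of $\mathcal E_d$ extends to an element of $\mathbf W^q\simeq\wh{\mathbf W}$.

Finally, let $X$ be a local family vanishing on $F^{<d}$. We show by descending induction on $d$ that it acts on $\bigoplus_jF_{\la_j}^{\le D}$ as an element of $\wh{\mathbf W}$. For $d>D$ there is nothing to prove. Choose $X'\in\wh{\mathbf W}$ which vanishes on $F^{<d}$, and agrees with $X$ in degree $d$ to high order at a given finite subset of $S/W_K$. By Lemma \ref{local},
$$X-X'=\sum U_kf_{kl}(W[0])U_l'+X'',$$
where $X''$ is a local family vanishing on $F^{\le d}$, and the $f_{kl}$ vanish to high order on that subset. Let the subset contain all points of $S/W_K$ which lie in the products of the spectra on the spaces $F^{\le D}_{\la_j}$. Then the sum acts on these spaces by zero, and the inductive assumption applies to $X''$. The case $d=0$ completes the proof.\qed

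\subsection{The case of $\sw_N$.}
Let $T_1(z),\ldots,T_{N-1}(z)$ be the currents of \cite{FF}, given by the deformed Miura transformation.

\begin{prop}
Their Fourier coefficients lie in $\W_{q,p}(\sw_N)$, and Theorem \ref{main3} remains true for the subalgebra which they generate.
\end{prop}

\noindent{\em Proof.} Group together the $i$th and $(i+1)$st factors of the Miura transformation, as in the proof of Theorem 1 of \cite{FF}. This expresses $T_k(z)$ through the current \eqref{T} of the $i$th boson and through the orthogonal bosons. So the Fourier coefficients lie in $\mathbf W^q$.

Form the matrix $\Phi_d$ from the vectors $T_{k_1}[-n_1]T_{k_2}[-n_2]\cdots v$, $n_1\geq n_2\geq\ldots>0$. The current $T_k(z)$ is a Laurent polynomial on the torus. Its highest term is $\e(\omega_k(\la))$ times a vertex operator. The bosons of these $N-1$ vertex operators form a basis, because $C(n)$ is invertible. Normal ordering of their product only moves $(n_1,n_2,\ldots)$ up in the dominance order. Hence the highest term of $\det\Phi_d$ is $\e(m_d\sum_k\omega_k(\la))$, with a coefficient which is non-zero at $\ep^0$.

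As in Lemma \ref{det}, the determinant is divisible by
$$\prod_{\al>0}\prod_{rs\le d}\big(\sin\pi(\al(\la)+u_{r,s})\big)^{\dim F^{d-rs}},$$
which has the same highest exponent. The quotient is $W$--invariant, by \eqref{detR}, \eqref{M} and Proposition \ref{sl2}. So it does not depend on $\la$. The same argument applies to $\Phi_d'$. Moreover, the eigenvalues of the $T_k[0]$ on $v$ are the fundamental characters, which are coordinates on $\h/\wh W$.

The proof of Lemma \ref{local} now applies to $\mathbf W^q$, with the $T_k$ in place of the $W^j$. So in bounded degree every element of $\mathbf W^q$ is a finite sum of terms $Uf(T[0])U'$. Such identities are preserved by conjugation with $\Psi$. Evaluating them at the points $\la_j$, we obtain the proposition.\qed

\end{document}
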